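# Quadratic points on curves and the dependence on the rank in uniform Mordell–Lang

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a curve of genus $g\ge3$ over a number field, neither hyperelliptic nor bielliptic, has at most $c(g)(5/2)^\rho$ quadratic points, where $\rho$ is the Mordell–Weil rank. For points that do not come from a double cover of a curve of small genus, the base improves to $1+\frac3{2g}+O(g^{-2})$. More generally, the uniform Mordell–Lang theorem for $d$-dimensional subvarieties of abelian varieties holds with any base larger than $\sqrt{(d+1)!}$. For rational points on curves of genus $g$ it holds with any base larger than $\sqrt{g/(g-1)}$.

## 1. Introduction

Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over a number field $F$. Let $\rho$ be the rank of $\operatorname{Jac}(C)(F)$, and let $C(F,2)$ be the set of points of degree at most $2$ over $F$. The words *hyperelliptic* and *bielliptic* are meant over $\overline{\mathbb Q}$.

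### Previous results

* Building on Dimitrov–Gao–Habegger [DGH] and Kühne [Kü], Ge [Ge] proved that $\#C(F,2)\le c(g,[F:\mathbb Q])^{1+\rho}$ if $g\geq 3$ and $C$ is neither hyperelliptic nor bielliptic.
* Gao–Ge–Kühne [GGK] proved the uniform Mordell–Lang conjecture. If $X$ is a subvariety of a polarized abelian variety of dimension $g$ and $\Gamma$ is a subgroup of rank $r$, then $X\cap\Gamma$ is covered by $c(g,\deg X)^{1+r}$ cosets contained in $X$. This improves Ge's bound to $c(g)^{1+\rho}$. Han–Luo–Yu [HLY] extended the theorem to semiabelian varieties, with a bound of the same shape.
* For rational points, Yu–Yuan–Zhou [YYZ] proved
$$\#C(F)\le 10^{13}g^8\min\Big\{1+\frac5{4\sqrt g},\ 1+\frac{3\log g}g\Big\}^{\rho}.\tag{1.1}$$

To my knowledge these are the best uniform bounds valid for arbitrary rank. For quadratic points and for general subvarieties, the base of the exponential is not explicit and depends on $g$ and on the degree.

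### New results

Call a point $P$ of degree $2$, with conjugate $\bar P$, *induced* if $P+\bar P$ is a fibre of a degree $2$ morphism from $C_{\overline{\mathbb Q}}$ to a smooth curve of genus less than $g/2$. Put
$$\beta_g=\frac{\sqrt{g(g-1)}}{g-2}=1+\frac3{2g}+O(g^{-2}).$$

**Theorem 1.** *For $g\ge3$ and $\varepsilon>0$ there is $c=c(g,\varepsilon)$ such that the following holds for every number field $F$ and every $C/F$ of genus $g$.*

*(a) At most $c\,(\beta_g+\varepsilon)^\rho$ points of $C(F,2)$ are not induced.*

*(b) If $C$ is neither hyperelliptic nor bielliptic, then*
$$\#C(F,2)\le c\,\big(\max\{\beta_g,\sqrt2\}+\varepsilon\big)^\rho .$$

The sequence $\beta_g$ decreases, with $\beta_3=\sqrt6$ and $\beta_6<\sqrt2$. So (b) gives $c(g)\,2.5^\rho$ for all $g\ge3$, and $c(g)\,1.42^\rho$ for $g\ge6$.

**Theorem 2.** *Let $A$ be an abelian variety of dimension $g$ over $\overline{\mathbb Q}$ with an ample line bundle $L$. Let $X\subseteq A$ be an irreducible subvariety of dimension $d$ with $\deg_LX\le D$. Let $\Gamma\subseteq A(\overline{\mathbb Q})$ be a subgroup of finite rank $r$. For $\varepsilon>0$ there is $c=c(g,D,\varepsilon)$ with the following properties.*

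*(a) The set $X\cap\Gamma$ is covered by at most $c\,\big(\sqrt{(d+1)!}+\varepsilon\big)^r$ cosets of abelian subvarieties, each contained in $X$.*

*(b) If $X$ is a curve and $X-X$ generates an abelian subvariety of dimension $\gamma\ge2$, then*
$$\#(X\cap\Gamma)\le c\,\big(\sqrt{\gamma/(\gamma-1)}+\varepsilon\big)^r.$$

*(c) If $A$ is simple and $X\neq A$, then*
$$\#(X\cap\Gamma)\le c\,\Big(\prod_{e=1}^d\sqrt{g/(g-e)}+\varepsilon\Big)^r.$$

The base in (a) depends only on $\dim X$. Part (b), applied to a curve of genus $g\geq2$ in its Jacobian, gives
$$\#C(F)\le c(g,\varepsilon)\big(\sqrt{g/(g-1)}+\varepsilon\big)^\rho .$$
Since $\sqrt{g/(g-1)}<1+\frac1{2(g-1)}$, this lowers the base in (1.1) for every $g\ge2$ and removes the factor $\log g$. Unlike the leading constant in (1.1), our constants $c$ are not explicit.

### Method and credit

To a subvariety $Y$ we attach the average $\Phi_Y$ of the orthogonal projectors onto its tangent spaces. The operator norm $\|\Phi_Y\|$ controls both the heights of the translates of $Y$ (§4) and a Vojta inequality for many points (§5). For a curve in its Jacobian, the two-point Vojta inequality applies to cosines above $1/\sqrt g$. The many-point inequality applies to cosines above $1/g$.

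The Diophantine argument follows the scheme of Vojta [Vo], Faltings [Fa2], Bombieri (see [BG, Ch. 11]) and Rémond [Ré]. Its new input is a volume estimate that combines holomorphic Morse inequalities with the law of large numbers. Demailly used this combination for jet differentials [De2]. The choice of polarization in §3 adapts an argument from the theory of Brascamp–Lieb inequalities [BCCT]. Bogomolov-type bounds that grow under translation appear in [Yu], [YYZ] and [HLY], and in [HLY] they replace Mumford's inequality. Here we determine the rate of growth in every dimension.

## 2. Conventions and quoted results

Varieties are over $\overline{\mathbb Q}\subset\mathbb C$ unless stated otherwise. Subvarieties are closed and irreducible. The degree of a closed set is the sum of the degrees of its components. We say that $Y$ *generates* the smallest abelian subvariety containing $Y-Y$.

The word *bounded* and the symbols $\ll$ and $O(\cdot)$ refer to constants that depend only on the numerical parameters of the statement at hand. These are $g$, a degree bound $D$, and real parameters such as $t,\eta,\varepsilon$. The constants never depend on $A$, $\Gamma$ or $r$.

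We write $h$ for the absolute logarithmic Weil height and normalize sums over places accordingly. The height of a polynomial is the projective height of its coefficient vector. For $Y\subseteq\mathbb P^N$ of dimension $e$ with Chow form $\operatorname{Ch}_Y$, put
$$h(Y)=\frac{h(\operatorname{Ch}_Y)}{(e+1)\deg Y}.$$

Line bundles are written additively, and $L\le M$ means that $M-L$ is nef. Call $L$ *good* if it is four times a symmetric ample bundle. A good bundle gives a projectively normal embedding and is determined by its Néron–Severi class.

For good $L$, let $|x|^2=\hat h_L(x)$ be the Néron–Tate height and $\langle\,,\rangle$ its pairing. With $\bar L$ the canonically metrized bundle, put
$$\hat h(Y)=\frac{\bar L^{e+1}\cdot Y}{(e+1)\deg Y},\qquad H_A=\max\{1,h_{\rm Fal}(A)\}.$$
Then $\hat h([m]Y)=m^2\hat h(Y)$. Let $\mu(Y)$ be the essential minimum of $|\cdot|^2$ on $Y$. If $L\le M\le cL$, then degrees, norms and essential minima for $L$ and $M$ agree up to factors bounded in terms of $c$ and $g$.

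We use the following known results. In (Q2)–(Q4), $L$ is good and $\deg A$ is bounded.

**(Q1) Zhang's inequalities** [Zh]. We have $0\le\hat h(Y)\le\mu(Y)\le(e+1)\hat h(Y)$.

**(Q2) Comparison of heights.** Some basis of $H^0(A,L)$ gives an embedding $A\subset\mathbb P^N$ such that $|h(Y)-\hat h(Y)|\ll H_A$ for all subvarieties $Y\subseteq A$, including points. The constant does not depend on $\deg Y$.

This is the Silverman–Tate estimate; compare [DGH, §8] and [GGK, Appendix A]. We recall why it holds for subvarieties. Stratify the relevant fine moduli spaces into finitely many affine varieties, over each of which $[2]$ is given by quartic forms without a common zero on the family. The Nullstellensatz and Tate's telescoping sum bound the distance between the canonical and standard metrics at each place. At a moduli point $s$, these bounds sum to $O(1+h(s))=O(H_A)$. The normalized heights of $Y$ for the two metrics differ by at most this sum. The height for the standard metric is $h(Y)+O_N(1)$ [BGS].

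**(Q3) The gap principle** [GGK, Theorem 1.2]. If $X$ has positive dimension, bounded degree and finite stabilizer, and generates $A$, then $\hat h(X)\gg H_A$.

The cited theorem says that the points of $X$ outside its Ueno locus with $|x|^2\le c_1H_A$ are not Zariski dense, for some $c_1=c_1(g,\deg X)>0$. The Ueno locus is a proper closed subset when the stabilizer is finite. So $\mu(X)\ge c_1H_A$, and (Q1) applies.

**(Q4) Boundedness.** The number of abelian subvarieties of $A$ of bounded degree is bounded [Ré, Proposition 4.1]. So is the number of good $M\le cL$ for bounded $c$. Indeed, $\operatorname{NS}(A)$ has bounded rank, and the positive definite form $\operatorname{Tr}((\phi_L^{-1}\phi_M)^2)$ has bounded denominators on it.

Even without a bound on $\deg A$, a subvariety of bounded degree generates an abelian subvariety of bounded degree [GGK, §2.2].

**(Q5) Arithmetic Bézout** [BGS]. Let $Y\subseteq\mathbb P^N$, and let $G$ be a form not vanishing on $Y$. Suppose $N$, $\deg Y$ and $\deg G$ are bounded. Then each component $Z$ of $Y\cap\{G=0\}$ has bounded degree and satisfies $h(Z)\ll h(Y)+h(G)+1$.

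**(Q6) Absolute Siegel lemma** ([DP, Lemme 4.7] with Hadamard's inequality). Let $W\subseteq\overline{\mathbb Q}^m$ have dimension $w\ge1$ and be defined by linear equations of height at most $B\geq 0$. Then $W$ contains a nonzero vector of height at most $\frac mw(B+\log m)+\log m+1$.

**(Q7) Faltings's product theorem** [Fa2, §3], [Ev]. The *index* of a power series in blocks of variables $\zeta_1,\dots,\zeta_n$, for weights $d_1,\dots,d_n$, is the minimum of $\sum_i|\kappa_i|/d_i$ over its monomials $\zeta_1^{\kappa_1}\cdots\zeta_n^{\kappa_n}$.

Given $n\ge2$, $e\geq1$ and $\delta>0$, there is $c$ with the following property. Let $P\neq0$ be a form on $(\mathbb P^e)^n$ of multidegree $(d_i)$ with $d_i/d_{i+1}\ge c$. Suppose its Taylor expansion at $(p_1,\dots,p_n)$ has index at least $\delta$. Then for some $i$ there is a nonzero form $G$ on $\mathbb P^e$ with
$$G(p_i)=0,\qquad\deg G\le c,\qquad d_i\,h(G)\le c\Big(h(P)+\sum_jd_j\Big).$$
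The references give a proper subvariety through $p_i$ with such bounds. One obtains $G$ by specializing its Chow form.

## 3. The averaged tangent projector

Lemmas 3.1 and 3.2 hold for any complex abelian variety $A$. Let $Y\subseteq A$ have dimension $e\ge1$, and regard its tangent spaces as subspaces of $T_A=\operatorname{Lie}A(\mathbb C)$. Define
$$\lambda(Y)=\max_{B\ne0}\frac{\dim Y-\dim\pi_B(Y)}{\dim B},$$
where $B$ runs over abelian subvarieties and $\pi_B:A\to A/B$ is the quotient map.

This number is unchanged by translating $Y$, or by replacing $A$ with an abelian subvariety containing $Y$. The definition gives:

* If $Y$ has infinite stabilizer, then $\lambda(Y)=1$.
* If $Y$ has finite stabilizer, then $\lambda(Y)\le e/(e+1)$, because the numerator is at most $\min\{e,\dim B-1\}$.
* If $Y$ is a curve generating an abelian subvariety of dimension $\gamma$, then $\lambda(Y)=1/\gamma$.
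* If $A$ is simple, then $\lambda(Y)=e/g$.

**Lemma 3.1.** *For every complex subspace $V\subseteq T_A$ and general $y\in Y$, we have $\dim(T_yY\cap V)\le\lambda(Y)\dim V$.*

*Proof.* Let $k$ be the generic dimension of the intersection, and assume $k>0$. Take $y\in Y(\mathbb C)$ very general. By the constant rank theorem, $Y\cap(y+\exp V)$ contains a $k$-dimensional manifold germ through $y$. Let $Z$ be its Zariski closure, and let $B$ be the abelian subvariety generated by $Z$.

Ax's theorem [Ax] gives $\dim V+\dim Z\ge k+\dim B$. Since $k\le\dim Z\le\dim B$, we obtain
$$\frac k{\dim V}\le\frac k{k+\dim B-\dim Z}\le\frac{\dim Z}{\dim B}.$$
Now $Z$ lies in the fibre of $\pi_B|_Y$ through $y$. There are countably many $B$ and $y$ is very general, so this fibre has the generic dimension. ∎

An ample class $M\in\operatorname{NS}(A)_{\mathbb R}$ defines a Hermitian product $(\,,)$ on $T_A$ and an invariant Kähler form $\omega$ representing $M$. Let $\Pi_y$ be the orthogonal projector onto $T_yY$, and put
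$$\Phi_{Y,M}=\frac1{M^e\cdot Y}\int_{Y^{\rm sm}}\Pi_y\,\omega^e .$$
This operator is self-adjoint with eigenvalues in $[0,1]$. It is continuous in $M$, and is unchanged by scaling $M$ or translating $Y$.

For a linear form $\xi$ on $T_A$, write $\omega_\xi=\frac i2\xi\wedge\bar\xi$. If $\xi=(\cdot,v)$, then $e\,\omega_\xi\wedge\omega^{e-1}=(\Pi_yv,v)\,\omega^e$ on $T_yY$. Hence
$$(\Phi_{Y,M}v,v)=\frac e{M^e\cdot Y}\int_Y\omega_\xi\wedge\omega^{e-1}.\tag{3.1}$$

**Lemma 3.2.** *Let $M$ be good, and let $Z$ be the curve cut out on $Y$ by $e-1$ general sections of $M$. Let $J$ be the Jacobian of its normalization. Let $\iota:J\to A$ be the induced homomorphism, and $\iota^\dagger:A\to J$ its adjoint for $M$ and the theta polarization. Then*
$$\Phi_{Y,M}=\frac e{M^e\cdot Y}\,\iota\iota^\dagger.$$
*In particular, $\Phi_{Y,M}\in\operatorname{End}(A)_{\mathbb R}$ for every real ample class $M$.*

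*Proof.* The integral in (3.1) equals $\int_Z\omega_\xi$. By the Riemann bilinear relations, this is the squared norm of $\iota^*\xi$ for the theta polarization, which is $(\iota\iota^\dagger v,v)$. The last assertion follows by scaling and continuity. ∎

Thus, up to a scalar, $\Phi_{Y,M}$ is the classical Morikawa–Matsusaka endomorphism.

**Lemma 3.3.** *Let $0<t<1$. Let $L$ be good, with $\deg A,\deg Y\le D$, and suppose $\lambda(Y)<t$. Then there is a good $M$ with $\|\Phi_{Y,M}\|<t$ and $L\le M\le cL$, where $c=c(g,D,t)$.*

*Proof.* We first find $M$, without a bound on $c$, for any complex triple $(A,L,Y)$. Write $\lambda=\lambda(Y)$, and let $\det M$ be the determinant of $M$ relative to $L$.

*Step 1. There is $c'>0$ such that $M^e\cdot Y\ge c'(\det M)^\lambda$ for all real ample $M\le L$.*

Choose an $L$-orthonormal basis $\xi_1,\dots,\xi_g$ of $T_A^*$ in which $M=\sum m_j|\xi_j|^2$, with $1=m_0\ge m_1\ge\dots\ge m_g>0$. Then
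$$M^e\cdot Y=e!\sum_{\#I=e}w_I\prod_{j\in I}m_j,\qquad w_I=\int_Y\bigwedge_{j\in I}\omega_{\xi_j}\ge0 .$$
Call $I$ admissible if $\#(I\cap[j,g])\le\lambda(g-j+1)$ for every $j$. For such $I$,
$$\prod_{j\in I}m_j=\prod_{j=1}^g(m_j/m_{j-1})^{\#(I\cap[j,g])}\ge(\det M)^\lambda .$$

Let $I_0$ be the set of $j$ such that, for general $y$, the restriction of $\xi_j$ to $T_yY$ is not in the span of the restrictions of $\xi_1,\dots,\xi_{j-1}$. Then $w_{I_0}>0$. Moreover,
$$\#(I_0\cap[j,g])=\dim\big(T_yY\cap\{\xi_1=\dots=\xi_{j-1}=0\}\big),$$
so $I_0$ is admissible by Lemma 3.1. Thus $\sum_{I\text{ admissible}}w_I$ is a positive continuous function on the compact space of orthonormal bases. This proves Step 1.

*Step 2. Existence.* Fix $\lambda<s<t$. By Step 1, the function
$$f(M)=\log(M^e\cdot Y)-s\log\det M$$
on the real ample classes $M\le L$ tends to $+\infty$ as $\det M\to0$. So it attains a minimum at some $M$.

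Let $\Pi$ be the spectral projector for the largest eigenvalue of $\Phi_{Y,M}$, and let $k$ be its rank. It is a polynomial in $\Phi_{Y,M}$, hence a self-adjoint element of $\operatorname{End}(A)_{\mathbb R}$. Therefore the Hermitian form $M_\tau=M((1-\tau\Pi)\,\cdot,\cdot)$ is a real ample class with $M_\tau\le L$ for $0\le\tau<1$. By (3.1),
$$0\le\frac d{d\tau}f(M_\tau)\Big|_{\tau=0}=k\big(s-\|\Phi_{Y,M}\|\big).$$
A suitable multiple of a nearby rational class is good, dominates $L$, and has $\|\Phi\|<t$.

*Step 3. Uniformity.* The triples $(A,L,Y)$ with degrees at most $D$ occur as fibres of a family over a $\overline{\mathbb Q}$-scheme $S$ of finite type. By Noetherian induction, it suffices to treat a dense open subset of an integral $S$. View the geometric generic fibre as a complex triple.

Suppose it has $\lambda\ge t$. An abelian subvariety attaining $\lambda$ spreads out over a finite cover of a dense open subset of $S$. After shrinking, $\lambda\ge t$ on all fibres, and there is nothing to prove.

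Otherwise, take $M$ from Step 2 on the geometric generic fibre, with $L\le M\le cL$ for some $c$. The bundle $M$, these inequalities, and the data $Z,\iota$ of Lemma 3.2 spread out in the same way. The characteristic polynomial of $\iota\iota^\dagger$ is constant in the resulting family. So $\|\Phi\|<t$ on all its fibres. ∎

## 4. Heights of translates and points in a ball

**Lemma 4.1.** *Let $L$ be good and $\dim Y=e\ge1$. There is a homomorphism $\ell:A(\overline{\mathbb Q})\to\mathbb R$ such that*
$$\hat h(Y+a)=\hat h(Y)+\ell(a)+|a|^2-\langle\Phi_{Y,L}\,a,a\rangle.$$
*The quadratic part is at least $(1-\|\Phi_{Y,L}\|)|a|^2$.*

*Proof.* Let $\bar P_a$ be the bundle $\phi_L(a)\in\operatorname{Pic}^0(A)$ with its canonical metric. It is additive in $a$. By the theorem of the cube, the pullback of $\bar L$ under translation by $a$ is $\bar L+\bar P_a$ plus a constant metrized line of degree $|a|^2$. Therefore
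$$\hat h(Y+a)=|a|^2+\frac1{(e+1)\deg Y}\sum_{j=0}^{e+1}\binom{e+1}j\,\bar L^{e+1-j}\bar P_a^{\,j}\cdot Y .$$
By (Q1), $\hat h(Y+ma)$ grows at most quadratically in $m$. So the terms with $j\ge3$ vanish. The terms $j=0,1$ give $\hat h(Y)+\ell(a)$.

The bundle $\bar P_a$ is flat: at each place, every curvature measure with a factor $c_1(\bar P_a)$ vanishes. This follows from multilinearity, because $\bar L+m\bar P_a$ is semipositive for all $m\in\mathbb Z$. Cutting by $e-1$ sections of $L$ therefore gives
$$\bar L^{e-1}\bar P_a^2\cdot Y=\bar P_a^2\cdot Z,$$
with $Z$ as in Lemma 3.2. The Faltings–Hriljac formula [Fa1], [Hr] gives
$$\bar P_a^2\cdot Z=-2\hat h_\Theta(\iota^\dagger a)=-2\langle\iota\iota^\dagger a,a\rangle.$$
The stated formula now follows from Lemma 3.2.

Finally, $\Phi_{Y,L}$ acts self-adjointly on $A(\overline{\mathbb Q})\otimes\mathbb R$, and there it is killed by its minimal polynomial on $T_A$. Hence $\langle\Phi_{Y,L}a,a\rangle\le\|\Phi_{Y,L}\|\,|a|^2$. ∎

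We next prove a uniform version of the inequality $\mu(Y)\ge\hat h(Y)$, with an arbitrarily small loss in the constant.

Let $Y\subsetneq\mathbb P^N$ have dimension $e$ and degree $\delta$. Its Chow form has degree $\delta$ in the Plücker coordinates of $e+1$ linear forms. For linear forms $u=(u_0,\dots,u_{e+1})$, put
$$\Psi_u(z)=\operatorname{Ch}_Y\Big(\sum_j(-1)^jz_j\,u_0\wedge\dots\wedge\widehat{u_j}\wedge\dots\wedge u_{e+1}\Big).\tag{4.1}$$
This is a form of degree $\delta$ in $z$, and $\Psi_u(u(y))=0$ for $y\in Y$. The coefficient of $z_j^\delta$ is $\pm\operatorname{Ch}_Y(u_0,\dots,\widehat{u_j},\dots,u_{e+1})$.

**Lemma 4.2.** *For $N\ge1$ and $\eta>0$ there are an integer $K=K(N,\eta)$ and a constant $c=c(N)$ with the following property. Let $Y\subsetneq\mathbb P^N$ have degree $\delta$, and let $\Sigma\subseteq Y$ consist of points of height at most $T\geq0$. If $h(Y)>(1+\eta)(T+c)$, then some form of degree $K\delta$ vanishes on $\Sigma$ but not on $Y$.*

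*Proof.* Let $K\ge2$ and $k=K\delta$. Suppose every form of degree $k$ that vanishes on $\Sigma$ vanishes on $Y$. By linear algebra, this remains true over every extension field.

Take $u$ generic, with indeterminate coefficients $U$. A generic projection is birational onto its image, so $\Psi=\Psi_u$ is the reduced equation of $u(Y)\subset\mathbb P^{e+1}$. Its coefficients are coprime in $\overline{\mathbb Q}[U]$, because those of $z_0^\delta$ and $z_1^\delta$ are non-proportional irreducible polynomials.

Let $S_k$ be the space of forms of degree $k$ in $z$ over $\overline{\mathbb Q}(U)$. Put $p=\dim S_{k-\delta}$ and $q=\dim S_k-p$. By our assumption, there are $y_1,\dots,y_q\in\Sigma$ such that evaluation at $u(y_1),\dots,u(y_q)$ has kernel exactly $\Psi S_{k-\delta}$.

Use monomial bases. Up to signs and a common factor $G\in\overline{\mathbb Q}(U)^\times$, the $q\times q$ minors of the evaluation matrix equal the complementary $p\times p$ minors of multiplication by $\Psi$. The latter minors are coprime, since multiplication by $\Psi$ remains injective modulo every irreducible element of $\overline{\mathbb Q}[U]$. Hence $G$ is a polynomial.

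The $p\times p$ minor indexed by the monomials divisible by $z_0^\delta$ is triangular and equals $\pm\operatorname{Ch}_Y(u_1,\dots,u_{e+1})^p$. Thus $\operatorname{Ch}_Y^p$ divides a nonzero minor $\Delta$ of the evaluation matrix.

The polynomial $\Delta$ has degree $qk$ in $U$. Expanding the determinant and using $q\le(e+2)^k$ gives $h(\Delta)\le qk(T+O_N(1))$. Gelfond's inequality [BG, Theorem 1.6.13] then gives
$$p\,h(\operatorname{Ch}_Y)\le qk(T+c(N)).$$
Also
$$\frac qp=\prod_{j=1}^{e+1}\frac{k+j}{k-\delta+j}-1\le\Big(\frac K{K-1}\Big)^{e+1}-1 .$$
Therefore
$$h(Y)\le\frac K{e+1}\Big(\Big(\frac K{K-1}\Big)^{e+1}-1\Big)(T+c).$$
The factor multiplying $T+c$ tends to $1$ as $K\to\infty$. For large $K$ this contradicts the hypothesis. ∎

**Proposition 4.3.** *Let $0<\eta<1$ and $c_0>0$. Let $L$ be good, with $\deg A,\deg Y\le D$ and $\hat h(Y)\ge c_0H_A$. Then*
$$\{y\in Y:|y|^2\le(1-\eta)\hat h(Y)\}$$
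*lies in a proper closed subset of $Y$ of bounded degree.*

*Proof.* Use the embedding of (Q2), with its constant $c_1$. For $y$ in the set and $m\ge1$,
$$h([m]y)\le T:=m^2(1-\eta)\hat h(Y)+c_1H_A,\qquad h([m]Y)\ge m^2\hat h(Y)-c_1H_A .$$
With $c$ from Lemma 4.2, we get
$$h([m]Y)-(1+\eta)(T+c)\ge\big(m^2\eta^2c_0-O(1)\big)H_A,$$
where $O(1)$ is independent of $m$. This is positive for some bounded $m$.

Lemma 4.2 now gives a form of bounded degree that vanishes at all these points $[m]y$ but not on $[m]Y$. Pull it back by $[m]$. ∎

## 5. A Vojta inequality for many points

**Lemma 5.1.** *Let $0<t<u<1$ with $u$ rational. There are $n\ge2$ with $un\in\mathbb Z$, and $\theta>0$, depending only on $g,t,u$, with the following property.*

*Let $L$ be good, and let $Y_1,\dots,Y_n\subseteq A$ have dimension $e\ge1$ and satisfy $\|\Phi_{Y_i,L}\|\le t$. For positive integers $a_i$, put*
$$Y=\prod_iY_i,\qquad\sigma(y)=\sum_ia_iy_i,\qquad\mathcal N=un\sum_ia_i^2\operatorname{pr}_i^*L .$$
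*Then $h^0(Y,k(\mathcal N-\sigma^*L))\ge\theta\,h^0(Y,k\mathcal N)$ for all sufficiently large $k$.*

*Proof.* The bundle $\mathcal N$ has curvature $\Omega=un\sum a_i^2\operatorname{pr}_i^*\omega$. At a smooth point $y$, put $Q(y)=\frac1n\sum_i\Pi_{y_i}$.

For a tangent vector $(v_i)$, put $w_i=a_iv_i$. Then $\Omega$ and $\sigma^*\omega$ correspond to the Hermitian forms $un\sum|w_i|^2$ and $|\sum w_i|^2$. The sum map $S:\bigoplus T_{y_i}Y_i\to T_A$ satisfies $SS^*=nQ$. So the nonzero eigenvalues of $\sigma^*\omega$ relative to $\Omega$ are those of $Q/u$, and
$$(\Omega-\sigma^*\omega)^{ne}=\det(1-Q/u)\,\Omega^{ne}.$$
This determinant has size $g$, whatever the value of $n$.

Normalize $\Omega^{ne}$ to a probability measure. It is the product of the normalized measures $\omega^e$ on the $Y_i$. So the $\Pi_{y_i}$ are independent, with means $\Phi_{Y_i,L}$. It follows that
$$\|\mathbb EQ\|\le t,\qquad\mathbb E\|Q-\mathbb EQ\|_{\rm HS}^2\le g/n,$$
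where the second norm is the Hilbert–Schmidt norm.

Put $\delta=(u-t)/2$. By Chebyshev's inequality, $\|Q\|\le u-\delta$ outside a set of probability $p\le g/(n\delta^2)$. Where this inequality holds, $\Omega-\sigma^*\omega$ is positive and $\det(1-Q/u)\ge\delta^g$. Everywhere we have $|\det(1-Q/u)|\le u^{-g}$, since $0\le Q\le1$.

Demailly's holomorphic Morse inequality [De1] bounds the volume of a Hermitian line bundle on a projective manifold from below. The bound is the integral of the top power of the curvature over the set where it has at most one negative eigenvalue. Applying this on a resolution of $Y$ gives
$$\operatorname{vol}(\mathcal N-\sigma^*L)\ge\big((1-p)\delta^g-pu^{-g}\big)\operatorname{vol}(\mathcal N).$$
For large $n$ the factor is at least $\delta^g/2$. Take $\theta=\delta^g/4$. ∎

**Proposition 5.2.** *Let $0<t<s<1$. There are $n=n(g,t,s)$ and $K=K(g,D,t,s)\geq1$ with the following property.*

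*Let $L$ be good with $\deg A\le D$. Let $Y_1,\dots,Y_n\subseteq A$ have dimension $e\ge1$ and degree at most $D$, with $\|\Phi_{Y_i,L}\|\le t$. Suppose that $R\ge K$ and $x_i\in Y_i$ satisfy*
$$|x_i|^2\ge R\,(H_A+\mu(Y_i)),\qquad|x_{i+1}|\ge K|x_i|,\qquad\Big|\sum_i\frac{x_i}{|x_i|}\Big|^2\ge sn^2 .$$
*Then some $x_i$ lies on a subvariety $Z\subset Y_i$ of dimension $e-1$ and degree at most $K$, with*
$$|x_i|^2\ge\frac RK\,(H_A+\mu(Z)).$$

*Proof.* Fix a rational $u\in(t,s)$, and take $n,\theta$ from Lemma 5.1. We choose $K$ last. The implied constants are independent of $K$, $R$ and the auxiliary parameters $\Lambda,k$ introduced below.

Use the embedding of (Q2), and put $H_i=H_A+\mu(Y_i)$. Then $h(Y_i)\ll H_i\le|x_i|^2/R$. By (Q5), (Q2) and (Q1), it suffices to find an index $i$ and a form $G$ of bounded degree with
$$G(x_i)=0,\qquad G|_{Y_i}\ne0,\qquad h(G)\ll|x_i|^2/R.\tag{5.1}$$

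*Step 1. Local coordinates.* The product of the Chow forms of the $Y_i$ has bounded degree. After a change of coordinates with bounded integer coefficients, we may therefore assume that $X_0,\dots,X_e$ have no common zero on any $Y_i$. They define finite surjections $\pi:Y_i\to\mathbb P^e$.

For $l>e$, let $G_{il}(X_0,\dots,X_e,X_l)$ be the irreducible relation on $Y_i$ between these coordinates. It divides the corresponding specialization of (4.1), in which the coefficient of $X_l^{\deg Y_i}$ is nonzero. So $G_{il}$ can be taken monic in $X_l$, with degree at most $D$ and height $\ll H_i$.

The form $X_0\prod_l\partial G_{il}/\partial X_l$ does not vanish identically on $Y_i$. If it vanishes at $x_i$, it satisfies (5.1). Assume from now on that this happens for no $i$.

Put $z_l=X_l/X_0$. By the Jacobian criterion, $Y_i$ is smooth at $x_i$, with local parameters $\zeta_i=(z_j-z_j(x_i))_{1\le j\le e}$.

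We need an Eisenstein estimate. For $l>e$, expand $G_{il}$ at $x_i$ and divide by its $X_l$-derivative there. The function $w=z_l-z_l(x_i)$ then satisfies an equation of bounded degree
$$w=\sum_{(\kappa,j)\ne(0,0),(0,1)}b_{\kappa j}\,\zeta_i^\kappa w^j,$$
where the vector $(1,(b_{\kappa j}))$ has height $\ll h(x_i)+H_i\ll|x_i|^2$.

By induction on $|\kappa|\geq1$, the coefficient of $\zeta_i^\kappa$ in $w$ is a polynomial in the $b$'s of degree at most $2|\kappa|-1$, with nonnegative integer coefficients. The sum of these integers is at most $\exp O(|\kappa|)$, because the solution with all $b$'s equal to $1$ is analytic near $0$. Hence there are $B_{iv}\ge1$ with
$$\sum_v\log B_{iv}\ll|x_i|^2$$
such that, for $\kappa\neq0$, the coefficient of $\zeta_i^\kappa$ in every $z_l$ has $v$-adic absolute value at most $B_{iv}^{|\kappa|}$.

Put $\|x_i\|_v=\max_{0\le l\le N}|z_l(x_i)|_v$. In a monomial of degree $m$ in $z_0,\dots,z_N$, the coefficient of $\zeta_i^\kappa$ is then bounded by
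$$\|x_i\|_v^{m}\,B_{iv}^{|\kappa|},\tag{5.2}$$
with an extra factor $2^{em+|\kappa|}$ if $v$ is archimedean.

*Step 2. Weights.* Let $\Lambda$ be large and put $a_i=\lfloor\Lambda/|x_i|\rfloor$. Use the notation $Y,\sigma,\mathcal N$ of Lemma 5.1, and write $x=(x_1,\dots,x_n)$. Let $k$ be large in terms of all the preceding data, and put
$$d_i=kun\,a_i^2,\qquad E=k\Lambda^2 .$$
Since $a_i|x_i|/\Lambda\to1$ as $\Lambda\to\infty$, the hypotheses give $d_i/d_{i+1}\ge K^2/2$ and
$$E\ll d_i|x_i|^2\ll E,\qquad kH_A\le\sum_id_iH_i\ll E/R,\tag{5.3}$$
$$k|\sigma(x)|^2-\sum_id_i|x_i|^2\ge(s-u)E.\tag{5.4}$$

*Step 3. An auxiliary section.* For large $k$, the space $H^0(Y,k\mathcal N)$ has a basis $\mathcal B$ consisting of monomials of multidegree $(d_i)$. Put $\sigma_\alpha=\sigma^*X_\alpha$. Let $W$ be the space of tuples $\mathbf f=(f_0,\dots,f_N)$ of linear combinations of $\mathcal B$ that satisfy
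$$f_\alpha\sigma_\beta^k=f_\beta\sigma_\alpha^k\quad\text{on }Y,\text{ for all }\alpha,\beta.\tag{5.5}$$
Multiplication by $(\sigma_\alpha^k)_\alpha$ embeds $H^0(Y,k(\mathcal N-\sigma^*L))$ in $W$. So $\dim W\ge\theta\,\#\mathcal B$ by Lemma 5.1, while the number of unknown coefficients is $(N+1)\#\mathcal B$.

The points $y\in Y$ with $|y_i|^2\le H_i$ for all $i$ are Zariski dense. It therefore suffices to impose (5.5) at these points. They satisfy $|\sigma(y)|^2\le n\sum a_i^2H_i$. So each resulting linear equation has height at most
$$\sum_id_ih(y_i)+k\,h(\sigma(y))\ll\sum_id_iH_i\ll E/R .$$
Also $\log\#\mathcal B\ll\sum d_i$. By (Q6), there is a nonzero $\mathbf f\in W$ with $h(\mathbf f)\ll E/R$.

*Step 4. The index.* Dehomogenize the $f_\alpha$ and expand them at $x$ in $\zeta=(\zeta_1,\dots,\zeta_n)$. Let $\nu$ be the least of their indices for the weights $d_i$, and let $\zeta^\kappa$ be a monomial attaining it. Let $c_\alpha$ be the coefficient of $\zeta^\kappa$ in $f_\alpha$. The vector $(c_\alpha)$ is nonzero.

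Choose $\beta$ with $\sigma_\beta(x)\ne0$. Then $f_\alpha=f_\beta\,(\sigma_\alpha/\sigma_\beta)^k$ near $x$. By minimality, no proper divisor of $\zeta^\kappa$ occurs in $f_\beta$. Hence
$$c_\alpha=c_\beta\,(\sigma_\alpha/\sigma_\beta)(x)^k.$$
The vector $(c_\alpha)$ therefore has height $k\,h(\sigma(x))$. Estimating its entries by (5.2) gives
$$k\,h(\sigma(x))\le h(\mathbf f)+\sum_id_ih(x_i)+O\Big(\sum_i|\kappa_i|\,|x_i|^2+\sum_id_i\Big).$$
By (Q2), (5.3) and (5.4), this implies
$$(s-u)E\ll E/R+\nu E.$$
If $K$ is large, it follows that $\nu\gg1$. Fix a nonzero component $f=f_\alpha$. It has index $\gg1$ at $x$ and height $\ll E/R$.

*Step 5. The product theorem.* The multihomogeneous coordinate ring $\mathcal R$ of $Y$ is a domain. It is finite over the polynomial ring $\mathcal R_0$ of $(\mathbb P^e)^n$, of bounded generic degree $\Delta=\prod\deg Y_i$.

Let $P$ be the norm of $f$. Since $\mathcal R_0$ is integrally closed, the characteristic polynomial of $f$ has coefficients in $\mathcal R_0$. So $P$ is a nonzero form of multidegree $(\Delta d_i)$, and $f$ divides $P$ in $\mathcal R$. Consequently $P$ has index at least $\nu/\Delta\gg1$ at $(\pi(x_1),\dots,\pi(x_n))$, for the weights $\Delta d_i$.

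To bound $h(P)$, fix a place $v$. The largest coefficient of $P$ is at most the supremum of $|P|_v$ on the unit polydisc over $\mathbb C_v$. At a general point of this polydisc, $P$ is the product of the values of $f$ at the $\Delta$ points of $\operatorname{Spec}\mathcal R$ above it. The remaining coordinates of these points are roots of the monic equations $G_{il}$. They are therefore bounded by the largest coefficient of $G_{il}$, times a bounded factor if $v$ is archimedean. Summing over $v$ gives
$$h(P)\ll h(f)+\sum_id_iH_i\ll E/R .$$

For large $K$, (Q7) applies to $P$. It gives an index $i$ and a nonzero form $G(X_0,\dots,X_e)$ of bounded degree that vanishes at $x_i$ and satisfies $d_ih(G)\ll E/R$. By (5.3) and the surjectivity of $\pi$, this form satisfies (5.1). ∎

## 6. The covering theorem

In a Euclidean space, an *$s$-cone* is a set $\{x\ne0:\langle x,w\rangle\ge\sqrt s\,|x|\}$ with $|w|=1$. Any $n$ points of an $s$-cone satisfy $\big|\sum x_i/|x_i|\big|^2\ge sn^2$.

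**Lemma 6.1.** *Let $0<s<s'<1$ and $c\geq1$. Let $V$ be a real vector space of dimension $r$ with Euclidean norms $|\cdot|_1\le|\cdot|_2\le c|\cdot|_1$. Then $V\setminus\{0\}$ is a union of $O_{c,s,s'}((1-s')^{-r/2})$ sets, each of which lies in an $s$-cone for each of the two norms.*

*Proof.* For a single norm this is the classical covering bound for spheres [Ro]. A cap of angular radius $\vartheta<\pi/2$ has relative measure $\gg r^{-1/2}\sin^r\vartheta$. Choosing slightly smaller caps at random covers a net of fixed mesh, which has $\exp O(r)$ points. The losses are absorbed because $s'>s$.

For two norms, fix $s<s_1<s'$ and a small $\eta>0$. Diagonalize the norms simultaneously and group nearby eigenvalues. This gives $V=\bigoplus V_j$, orthogonal for both norms and with a bounded number of summands, such that the norms are proportional on each $V_j$ up to a factor $1+\eta$. Cover each $V_j\setminus\{0\}$ by $\ll(1-s')^{-\dim V_j/2}$ $s_1$-cones for $|\cdot|_1$.

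Let $x=\sum x_j$ satisfy $|x|_1=1$. Let $w_j$ be the unit axis of a cone containing $x_j$, or any of the axes if $x_j=0$. Put $w=\sum|x_j|_1w_j$. For every norm of the form $|x|^2=\sum b_j|x_j|_1^2$, we have
$$|w|=|x|,\qquad\langle x,w\rangle\ge\sqrt{s_1}\,|x|^2.$$
These norms include $|\cdot|_1$ and a norm within a factor $1+\eta$ of $|\cdot|_2$.

Choose $\eta$ small in terms of $s$ and $s_1$, and then round the coefficients $|x_j|_1$ to a sufficiently fine fixed grid. The cosine between $x$ and $w$ stays at least $\sqrt s$ for both norms. The number of possible rounded vectors $w$ is $\ll(1-s')^{-r/2}$. ∎

**Theorem 6.2.** *Let $0<t<t'<1$. There is $c=c(g,D,t,t')$ with the following property. Let $L$ be good, and let $X\subseteq A$ have dimension $d\ge1$, degree at most $D$, and $\lambda(X)\le t$. Let $\Gamma$ have rank $r$. Then $X\cap\Gamma$ is contained in the union of*

*(i) at most $c\,(1-t')^{-r/2}$ proper subvarieties of $X$ of degree at most $c$, and*

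*(ii) all positive-dimensional subvarieties $Y\subset X$ with $\deg Y\le c$ and $\lambda(Y)>t$.*

*Proof.* Fix $t<t_1<t_2<t_3<s<t'$. We may assume $X\cap\Gamma\ne\emptyset$. Translate $X$ by a point of this set so that $0\in X$. Replace $A$ by the abelian subvariety generated by $X$, which has bounded degree by (Q4). Replace $\Gamma$ by the division hull of its intersection with this subvariety. Then $\Gamma$ has dense image in $V=\Gamma\otimes\mathbb R$, and $\dim V\le r$.

By Lemma 3.3, we may replace $L$ by a comparable good bundle and assume $\|\Phi_{X,L}\|<t_1$. Call a subset of $X$ *thin* if it lies in a proper closed subset of bounded degree.

*Step 1. Centring.* By Lemma 4.1, the function $q(a)=\hat h(X-a)$ extends to a quadratic polynomial on $V$, with quadratic part at least $(1-t_1)|a|^2$. Let $h_0$ be its minimum, attained at $a_0$. Since $\lambda(X)<1$, the stabilizer of $X$ is finite. Applying (Q3) to the translates $X-a$ with $a\in\Gamma$ gives $h_0\gg H_A$.

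We have $q(a)\ge h_0+(1-t_1)|a-a_0|^2$. Translating $X$ by an element of $\Gamma$, we can make $|a_0|$ as small as we wish. So we may assume
$$q(0)\le2h_0,\qquad q(a)\ge h_0/2+(1-t_2)|a|^2\quad(a\in V).$$
In particular, $H_A+\mu(X)\ll h_0$ by (Q1).

*Step 2. Thin sets.* Choose $0<\eta<1/2$ with $(1-\eta)(1-t_2)\ge1-t_3$. We claim that for each $a\in V$ the set
$$\{x\in X\cap\Gamma:|x-a|^2\le h_0/4+(1-t_3)|a|^2\}\tag{6.1}$$
is thin. The squared radius is strictly less than $(1-\eta)q(a)$. So for $a'\in\Gamma$ close enough to $a$, all points of (6.1) satisfy $|x-a'|^2\le(1-\eta)q(a')$. Proposition 4.3, applied to $X-a'$, proves the claim.

Now take an $s$-cone with unit axis $w$. Let $\tau>0$ and put $a=\tau w/\sqrt s$. For $x$ in the cone,
$$|x-a|^2\le|x|^2-2\tau|x|+\tau^2/s=(|x|-\tau)^2+(1-s)|a|^2 .$$
If $\tau\le|x|\le(1+\sqrt{s-t_3})\,\tau$, this is at most $(1-t_3)|a|^2$. Using a bounded number of such intervals, we obtain:

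$(*)$ *For bounded $K$ and any $\tau>0$, the points of $X\cap\Gamma$ in one $s$-cone with $\tau\le|x|\le K\tau$ form a thin set.*

*Step 3. Constants.* We define bounded numbers $D_e$ and $K_e$ by descending induction, starting with a bound $D_d$ for $\deg X$.

Suppose $e\geq 1$ and $D_e$ is given. Lemma 3.3 and (Q4) provide a set $\mathcal M_e$ of boundedly many good bundles, each between $L$ and a bounded multiple of $L$, with the following property. Every $Y$ of dimension $e$ with $\deg Y\le D_e$ and $\lambda(Y)\le t$ satisfies $\|\Phi_{Y,M}\|<t_1$ for some $M\in\mathcal M_e$.

Apply Proposition 5.2 to each $(A,M)$, with parameters $(t_1,s)$ and subvarieties of $L$-degree at most $D_e$. Since $M$ and $L$ are comparable, it remains true with a larger bounded constant $K_e$ if degrees, essential minima and lengths are measured with $L$. Only the condition on $\Phi$ and the condition on $\sum x_i/|x_i|$ still refer to $M$. Put $D_{e-1}=K_e$.

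Finally, put $R_0=1$ and $R_e=K_1\cdots K_e$. Call $x\in X\cap\Gamma$ *$e$-large* if it lies on a subvariety $Y\subseteq X$ with
$$\dim Y=e,\qquad\deg Y\le D_e,\qquad|x|^2\ge R_e\,(H_A+\mu(Y)).$$
No point is $0$-large, since $\mu(\{x\})=|x|^2$.

*Step 4. Points that are not $d$-large.* These satisfy $|x|^2<R_d(H_A+\mu(X))\ll h_0$. Those with $|x|^2\le h_0/4$ form a thin set, by (6.1) with $a=0$. By Lemma 6.1 and $(*)$, the others are covered by $\ll(1-t')^{-r/2}$ thin sets.

*Step 5. Points that are $d$-large.* Such a point is $e$-large but not $(e-1)$-large for some $e\ge1$. Choose a subvariety $Y$ witnessing that it is $e$-large. If $\lambda(Y)>t$, the point is covered by (ii). Otherwise choose $M\in\mathcal M_e$ with $\|\Phi_{Y,M}\|<t_1$.

There are boundedly many pairs $(e,M)$. Fix one, and apply Lemma 6.1 to the norms of $L$ and $M$. This divides the corresponding points into $\ll(1-t')^{-r/2}$ sets, each contained in an $s$-cone for each norm. Let $\Sigma$ be one of these sets.

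There are no $x_1,\dots,x_n\in\Sigma$ with $|x_{i+1}|\ge K_e|x_i|$ for all $i$. Otherwise Proposition 5.2, with $R=R_e$, would make some $x_i$ an $(e-1)$-large point.

If $\Sigma\neq\emptyset$, let $\tau\ge1$ be the infimum of $|x|$ on $\Sigma$. Select a point of norm at most $2\tau$, remove all points of norm at most $2K_e\tau$, and repeat. By the previous paragraph, this exhausts $\Sigma$ in fewer than $n$ steps. So $\Sigma$ is thin by $(*)$.

The components of the closed sets obtained in Steps 4 and 5 give the subvarieties in (i). ∎

## 7. Proof of Theorem 2

Replace $L$ by the good bundle $4(L+[-1]^*L)$. As in the proof of Theorem 6.2, we may assume that $X$ generates $A$, so that $\deg A$ is bounded. Whenever we apply Theorem 6.2, we take $t'$ sufficiently close to $t$ in terms of $\varepsilon$.

**(b)** Take $t=\lambda(X)=1/\gamma$. There are no subvarieties of type (ii), and those of type (i) are points.

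**(c)** Take $t=d/g$. There are no subvarieties of type (ii), since $\lambda(Y)=\dim Y/g$. Apply induction on the dimension to the subvarieties of type (i).

**(a)** We use induction on $d$. The case $d=0$ is trivial.

Suppose first that the identity component $B$ of the stabilizer of $X$ is nonzero. It has bounded degree. Indeed, the stabilizer is $\bigcap_{x\in X}(X-x)$, and any intersection of subvarieties of bounded degree in $\mathbb P^N$ has bounded degree. The complementary abelian subvariety $B^\perp$ then also has bounded degree. Put
$$X'=X\cap B^\perp,\qquad\Gamma'=B^\perp\cap(\Gamma+B).$$
Since $B^\perp\to A/B$ is an isogeny, $\dim X'<d$ and $\operatorname{rank}\Gamma'\le r$. Moreover $X\cap\Gamma\subseteq(X'\cap\Gamma')+B$. Apply the induction hypothesis to the components of $X'$, and add $B$ to the resulting cosets.

Now suppose that $X$ has finite stabilizer, and apply Theorem 6.2 with $t=d/(d+1)$. A subvariety $Y$ of type (ii) has $\lambda(Y)>d/(d+1)$, so its stabilizer is infinite. As above, the identity component $B$ of that stabilizer has bounded degree. By (Q4) there are boundedly many such $B$.

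For each of them, $Y$ lies in $\bigcap_{b\in B}(X-b)$, which is a proper closed subset of $X$ of bounded degree. Hence $X\cap\Gamma$ is covered by $\ll(1-t')^{-r/2}$ proper subvarieties of bounded degree. Since $(1-t)^{-1/2}=\sqrt{d+1}$, the induction hypothesis completes the proof. ∎

## 8. Proof of Theorem 1

Work over $\overline{\mathbb Q}$. Let $j:C\to J=\operatorname{Jac}(C)$ be an Abel–Jacobi embedding, and let $L$ be four times a symmetric theta bundle. The surface $W=j(C)+j(C)$ has degree bounded in terms of $g$.

For a curve $Z\subset W$, let $\gamma(Z)$ be the dimension of the abelian subvariety it generates. For an involution $\iota$ of $C$, put
$$Z_\iota=\{j(P)+j(\iota P):P\in C\}.$$
This set generates the pullback of $\operatorname{Jac}(C/\iota)$, whose dimension is the genus of $C/\iota$.

**Lemma 8.1.** *Let $g\ge3$.*

*(1) We have $\lambda(W)=2/g$.*

*(2) The number of curves $Z\subset W$ of bounded degree with $\gamma(Z)\le g-2$ is bounded.*

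*(3) Every curve $Z\subset W$ with $\gamma(Z)<g/2$ equals $Z_\iota$ for an involution $\iota$ whose quotient has genus $\gamma(Z)$.*

*Proof.* For an abelian subvariety $B\ne J$, put $\varphi=\pi_B\circ j$. The curve $\varphi(C)$ generates $J/B$. If $\dim B\le g-2$, then $\varphi(C)+\varphi(C)$ is a surface. Otherwise it would be a curve stable under translation by $\varphi(C)-\varphi(C)$, hence by all of $J/B$.

(1) The generic fibre of $\pi_B|_W$ has dimension $0$, $1$ or $2$ according as $\dim B\le g-2$, $\dim B=g-1$ or $B=J$. Now use $1/(g-1)\le2/g$.

(2) By (Q4), there are boundedly many possibilities for the abelian subvariety $B$ generated by $Z$. For each of them, $Z$ is the image of a curve contracted by the generically finite morphism $C\times C\to J/B$. By the Hodge index theorem, the contracted curves have negative definite intersection matrix. Their number is therefore at most $b_2(C\times C)=4g^2+2$.

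(3) Let $B$ be generated by $Z$, and choose an irreducible curve $\tilde Z\subset C\times C$ mapping onto $Z$. Both projections of $\tilde Z$ are surjective, since otherwise $Z$ would be a translate of $j(C)$ and would generate $J$.

On $\tilde Z$, the sum $\varphi(P)+\varphi(Q)$ is a constant $b$. So the map $z\mapsto b-z$ preserves $\varphi(C)$ and induces an involution $\iota_1$ of its normalization $C_1$. If $\psi:C\to C_1$ is the induced map, then $\psi(Q)=\iota_1\psi(P)$ on $\tilde Z$.

The genus of $C_1$ satisfies
$$g_1\ge g-\gamma(Z)\ge(g+1)/2.$$
By Riemann–Hurwitz, either $\psi$ is an isomorphism, or $\psi$ is an étale double cover and both inequalities are equalities. In the first case, $\tilde Z$ is the graph of an involution of $C$.

In the second case, $\operatorname{Jac}(C_1)\to J/B$ is an isogeny. So $\iota_1$ acts as $-1$ on $\operatorname{Jac}(C_1)$ and is a hyperelliptic involution. It fixes the $2$-torsion point defining $\psi$, so it has two lifts to $C$. The curve $\tilde Z$ is the graph of one of these lifts. The square of a lift is a deck transformation that fixes the points above a fixed point of $\iota_1$, so it is the identity.

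In both cases $Z=Z_\iota$ for an involution $\iota$, and the genus of $C/\iota$ is $\gamma(Z)$. ∎

**Proof of Theorem 1.** Theorem 2(b) bounds the number of rational points, since $\sqrt{g/(g-1)}\le\beta_g$.

To a point $P$ of degree $2$, attach $x_P=j(P)+j(\bar P)\in W$. Differences of such points lie in $J(F)$. So all of them lie in a group $\Gamma$ of rank $r\le\rho+1$.

**(a)** If $P$ is not induced, then $P+\bar P$ is not a fibre of a degree $2$ map to $\mathbb P^1$. It is therefore the only effective divisor in its class. Hence $P\mapsto x_P$ is at most two-to-one on these points. By Lemma 8.1(3), such an $x_P$ lies on no curve $Z\subset W$ with $\gamma(Z)<g/2$.

Apply Theorem 6.2 to $W$ with $t=2/g$. The subvarieties of type (ii) are curves with $\gamma(Z)<g/2$, so they contain none of our points. Thus, for any $\eta>0$, our points are covered by
$$\ll\big(\sqrt{g/(g-2)}+\eta\big)^r$$
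points and curves of bounded degree. We may discard the curves with $\gamma(Z)<g/2$. The others have $\gamma(Z)\geq2$, and Theorem 2(b) applies to them.

* By Lemma 8.1(2), boundedly many of these curves have $g/2\le\gamma(Z)\le g-2$. Each contains $\ll(\sqrt{g/(g-2)}+\eta)^r$ points of $\Gamma$.
* Each remaining curve has $\gamma(Z)\ge g-1$ and contains $\ll(\sqrt{(g-1)/(g-2)}+\eta)^r$ points of $\Gamma$.

Since
$$\sqrt{\frac g{g-2}}\cdot\sqrt{\frac{g-1}{g-2}}=\beta_g,$$
part (a) follows on taking $\eta$ small.

**(b)** It remains to count the induced points. As $C$ is not hyperelliptic, $P\mapsto x_P$ is at most two-to-one on all points of degree $2$. If $P$ is induced, then $x_P\in Z_\iota$ for an involution $\iota$, and $C/\iota$ has genus at least $2$ by hypothesis.

There are at most $84(g-1)$ involutions. Each $Z_\iota$ has bounded degree, since it is a translate of $(1+\iota_*)j(C)$ and $(1+\iota_*)^*L\le4L$. By Theorem 2(b), each contains $\ll(\sqrt2+\varepsilon)^r$ points of $\Gamma$. Together with (a), this proves (b). ∎

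## References

[Ax] J. Ax, *Some topics in differential algebraic geometry I*, Amer. J. Math. 94 (1972).

[BCCT] J. Bennett, A. Carbery, M. Christ, T. Tao, *The Brascamp–Lieb inequalities: finiteness, structure and extremals*, Geom. Funct. Anal. 17 (2008).

[BG] E. Bombieri, W. Gubler, *Heights in Diophantine Geometry*, Cambridge University Press, 2006.

[BGS] J.-B. Bost, H. Gillet, C. Soulé, *Heights of projective varieties and positive Green forms*, J. Amer. Math. Soc. 7 (1994).

[De1] J.-P. Demailly, *Champs magnétiques et inégalités de Morse pour la d″-cohomologie*, Ann. Inst. Fourier 35 (1985).

[De2] J.-P. Demailly, *Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture*, Pure Appl. Math. Q. 7 (2011).

[DGH] V. Dimitrov, Z. Gao, P. Habegger, *Uniformity in Mordell–Lang for curves*, Ann. of Math. 194 (2021).

[DP] S. David, P. Philippon, *Minorations des hauteurs normalisées des sous-variétés des tores*, Ann. Scuola Norm. Sup. Pisa 28 (1999).

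[Ev] J.-H. Evertse, *An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma*, Acta Arith. 73 (1995).

[Fa1] G. Faltings, *Calculus on arithmetic surfaces*, Ann. of Math. 119 (1984).

[Fa2] G. Faltings, *Diophantine approximation on abelian varieties*, Ann. of Math. 133 (1991).

[Ge] T. Ge, *Uniformity of quadratic points*, arXiv preprint, 2021.

[GGK] Z. Gao, T. Ge, L. Kühne, *The Uniform Mordell–Lang Conjecture*, arXiv:2105.15085.

[HLY] Z. Han, W. Luo, J. Yu, *Uniform Mordell–Lang conjecture for semiabelian varieties*, arXiv:2609.17233.

[Hr] P. Hriljac, *Heights and Arakelov's intersection theory*, Amer. J. Math. 107 (1985).

[Kü] L. Kühne, *Equidistribution in families of abelian varieties and uniformity*, arXiv:2101.10272.

[Ré] G. Rémond, *Décompte dans une conjecture de Lang*, Invent. Math. 142 (2000). See also *Inégalité de Vojta en dimension supérieure*, Ann. Scuola Norm. Sup. Pisa 29 (2000).

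[Ro] C. A. Rogers, *Covering a sphere with spheres*, Mathematika 10 (1963).

[Vo] P. Vojta, *Siegel's theorem in the compact case*, Ann. of Math. 133 (1991).

[Yu] X. Yuan, *Arithmetic bigness and a uniform Bogomolov-type result*, arXiv:2108.05625.

[YYZ] J. Yu, X. Yuan, S. Zhou, *Quantitativity on the number of rational points in the Mordell conjecture*, arXiv:2602.01820.

[Zh] S. Zhang, *Small points and adelic metrics*, J. Algebraic Geom. 4 (1995).
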